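\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Pb}{P_{\mathrm b}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator*{\slim}{s-lim}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Structure formulas for time-dependent potentials]{Structure formulas for wave operators of moving and time-dependent potentials}
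\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure formula for the wave operators of $-\Delta+V(t,x)$ in $\R^n$, $n\ge3$, and their boundedness on $L^p$, $1\le p\le\infty$, with no frequency cutoff. The potential consists of several large wells which move, change shape, and may carry bound states. Charge transfer models are a special case. The power rate at which the wells are allowed to change is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_0=-\Delta$ on $\R^n$, $n\ge3$. Zero energy is called \emph{regular} for $H_0+V$ if $(H_0+V)\psi=0$ has no nonzero continuous solution which vanishes at infinity. Under this condition, and for sufficiently smooth and decaying $V$, Yajima \cite{Yaj2,Yaj3} showed that the wave operators $W_\pm$ of $H_0+V$ are bounded on $L^p$, $1\le p\le\infty$. See \cite{CMY} for an account of the later developments. In three dimensions, Beceanu and Schlag traced these bounds to the fact that $W_\pm$ are averages of rigid motions. Write $S_\omega x=x-2(x\cdot\omega)\omega$.

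\begin{theorem}[\cite{BS1}]\label{thm:BS}
Let $V$ be real with $\la x\ra^\beta V\in L^2(\R^3)$ for some $\beta>1$, and let zero energy be regular. Then
\[
(W_+f)(x)=f(x)+\int_{\Sph^2}\int_{\R^3}g(x,dy,\omega)f(S_\omega x-y)\,d\omega,
\]
where $\sup_x|g(x,dy,\omega)|\,d\omega$ is a finite measure.
\end{theorem}

In \cite{BS2} they obtained this representation for potentials which are small in a scaling invariant norm. One of their motives was the linearization of nonlinear equations about solitons.

Our goal is a structure formula for potentials which depend on time. There are two standard sources of these: (i) the potential generated by several solitons consists of wells which move apart while their parameters change; (ii) in the charge transfer model of atomic collisions, an electron is scattered by nuclei on prescribed trajectories. Let $U(t,s)$ be the propagator of $H(t)=H_0+V(t,x)$, and put
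\[
W_+=\slim_{t\to\infty}U(0,t)e^{-itH_0}.
\]
The proofs in \cite{Yaj2,Yaj3,BS1,BS2} express $W_+$ through resolvents at a fixed energy. No such expression is available for $H(t)$.

Asymptotic completeness for charge transfer models is due to Yajima \cite{Yaj1}, see also \cite{Graf,Wul}. Rodnianski, Schlag and Soffer \cite{RSS} proved dispersive estimates for wells of fixed shape moving on straight lines, and Cai \cite{Cai} obtained the $L^1\to L^\infty$ bound for these in $\R^3$. For small time-dependent potentials see \cite{RS}. The closest work on the wave operators themselves is that of Soffer and Wu \cite{SW1}. In $\R^3$ they bound $W_+$ on $L^p$ \emph{after a cutoff to high frequencies}, for a localized potential satisfying Mikhlin-type conditions in~$t$. They also treat potentials which are integrable in time. They point out that their scheme breaks down at low frequencies, and the sequel \cite{SW2} deals with low frequencies for static potentials. We are not aware of an $L^p$ bound, $p\ne2$, for the full wave operator even in the case of two fixed wells in uniform relative motion.

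We work with the following class. Throughout, $\cS=\cS(\R^n)$.

\begin{definition}\label{def:adm}
For a Fr\'echet space $E$, let $S^m(E)$ consist of the smooth $b:[0,\infty)\to E$ such that $\{\la t\ra^{l-m}\partial_t^lb(t)\}_{t\ge0}$ is bounded in $E$ for each $l\ge0$. The potential
\[
V(t,x)=\sum_{j=1}^JV_j(t,x-\gamma_j(t)),\qquad \gamma_j(t)=v_jt+c_j(t),
\]
is \emph{admissible} if
\begin{itemize}
\item[(A1)] $V_j\in S^0(\cS)$ is real-valued;
\item[(A2)] the velocities $v_j\in\R^n$ are distinct, and $\dot c_j\in S^{-1}(\R^n)$;
\item[(A3)] zero energy is regular for $H_0+q$ whenever $q$ is a limit point in $\cS$ of some $V_j(t)$ as $t\to\infty$.
\end{itemize}
\end{definition}

There is no smallness assumption, bound states are allowed, and $V_j(t)$ need not converge. The usual charge transfer model has $V_j$ and $c_j$ independent of~$t$. Other examples, subject to (A3) and with Schwartz $q_0,q_1$, are
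\[
q_0(x)+\sin(\log(1+t))\,q_1(x),\qquad q_0(x)+q_1\big(x-\sin(\log(1+t))\,e\big),\quad e\in\R^n,
\]
both taken from \cite{SW1}. Condition (A2) also allows $c_j(t)\sim e\log t$, as on a hyperbolic Kepler orbit. Our main result is the following.

\begin{theorem}\label{thm:struct}
Let $n\ge3$, let $V$ be admissible, and suppose that the $c_j$ are bounded. Then $W_+-I$ has an integral kernel $K$ with
\begin{equation}\label{eq:K}
|K(x,y)|\le C\big(|x-y|+\big||x|^2-|y|^2\big|\big)^{1-n}.
\end{equation}
Consequently, for $f\in L^2$,
\begin{equation}\label{eq:struct}
(W_+f)(x)=f(x)+\int_{\Sph^{n-1}}\int_\R g(x,r,\omega)f(S_\omega x+2r\omega)\,dr\,d\omega,
\end{equation}
where $|g(x,r,\omega)|\le C\la r\ra^{1-n}$. The same holds for $W_+^*$.
\end{theorem}

The map $x\mapsto S_\omega x+2r\omega$ is the reflection in the hyperplane $x\cdot\omega=r$. Thus \eqref{eq:struct} is the formula of Theorem~\ref{thm:BS}, with a pointwise bound on the structure function. By Minkowski's inequality, $W_+$ and $W_+^*$ are bounded on every Banach function space on which reflections act isometrically, such as the Lebesgue, Lorentz and Morrey spaces. They are also bounded on $\la x\ra^\beta L^p$ for $|\beta|<n-2$. The $L^p$ bounds do not require the $c_j$ to be bounded.

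\begin{theorem}\label{thm:Lp}
Let $n\ge3$ and let $V$ be admissible. Then $W_+$ and $W_+^*$ are bounded on $L^p(\R^n)$ for all $1\le p\le\infty$. One has $W_+W_+^*=I-\Pb$, where $\Pb$ is a finite rank projection with Schwartz kernel, and
\begin{equation}\label{eq:disp}
\|U(t,0)(I-\Pb)f\|_\infty\le Ct^{-n/2}\|f\|_1,\qquad t>0.
\end{equation}
\end{theorem}

If $V(-t,x)$ is admissible as well, complex conjugation gives the same results for $W_-$. The scattering operator $W_+^*W_-$ is then bounded on every~$L^p$.

In (A1) and (A2) each time derivative gains a factor $t^{-1}$. This cannot be relaxed to $t^{-1+\eps}$, even for a single small well.

\begin{theorem}\label{thm:sharp}
Let $n\ge3$ and $0<\eps<\frac13$. Let $\Phi\in C_c^\infty((\R/2\pi\Z)\times\R^n)$ be real and not independent of its first variable. If $\kappa\ne0$ is real and small enough, then the wave operator $W_+$ of $V(t,x)=\kappa\,\Phi(\la t\ra^\eps,x)$ is unbounded on $L^p$ for every $p\ne2$.
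\end{theorem}

This covers an oscillating depth, $\Phi=\cos\vartheta\; q(x)$, as well as an oscillating position, $\Phi=q(x-e\cos\vartheta)$. Condition (A3) cannot be dropped either, since a threshold resonance destroys \eqref{eq:disp} already for static potentials \cite{JK}.

The proof does not sum a Born series at large times. We divide the fundamental solution by the free one and show that, near each well, the quotient is a symbol of order zero in $t$, uniformly in the source point. One integration by parts in $t$ then yields \eqref{eq:K}. The symbol bounds come from commuting the equation with the Galilean and pseudo-conformal vector fields, cf.~\cite{GV}, in the manner of Klainerman \cite{Kla}. The point is that these fields commute with Galilean boosts, so the same fields serve all wells at once. They reduce the problem to local decay at the rate $t^{-n/2}$. Bound states are removed by the adiabatic iteration of Nenciu \cite{Nen} and an absorbing term as in \cite{Bec}.

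Our regularity and decay assumptions are much stronger than those of \cite{BS1,BS2,SW1}, and we make no attempt to weaken them. We do not treat the matrix Hamiltonians of \cite{RSS}, and we do not know whether \eqref{eq:struct} has an analogue for unbounded~$c_j$.

\section{The propagator and its bound states}\label{sec:bound}

From now until Section~\ref{sec:sharp}, $V$ is admissible. Put $L=i\partial_t-H_0$. The commutator of $x^\alpha\partial^\beta$ with $H(t)$ is a combination, with bounded coefficients, of operators $x^{\alpha'}\partial^{\beta'}$ with $2|\alpha'|+|\beta'|<2|\alpha|+|\beta|$. By Duhamel's formula and induction, $U(t,s)$ preserves $\cS$, and each Schwartz seminorm grows at most polynomially in $|t-s|$. By duality $U(t,s)$ acts on $\cS'$, and solutions in $\cS'$ are determined by their data.

The frame of the $j$-th well is given by the unitary operators
\[
(G_j(t)f)(x)=e^{i(v_j\cdot x/2-|v_j|^2t/4)}f(x-v_jt),\qquad \Gamma_j(t)=G_j(t)\Theta_{c_j(t)},
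\]
where $\Theta_cf=f(\cdot-c)$. One has
\begin{equation}\label{eq:frame}
G_j^{-1}LG_j=L,\qquad \Gamma_j^{-1}L\Gamma_j=L-i\dot c_j\cdot\nabla,\qquad V=\sum_j\Gamma_jV_j\Gamma_j^{-1}.
\end{equation}
By (A2), $|c_j(t)-c_j(s)|\les\log(2t/s)$ for $1\le s\le t$. Hence $|\gamma_j(t)-\gamma_k(t)|\simeq t$ for $j\ne k$ and large~$t$.

We identify $\cS_2=\cS(\R^{2n})$ with a space of integral operators, and $\cS$ with a space of multiplication operators. Set
\[
\cK^m=S^m(\cS_2),\qquad \cP^m=S^m(\cS)+\cK^m,\qquad \cK^{-\infty}=\bigcap_m\cK^m.
\]
The same notation is used for families defined only for large $t$. Conjugation by $\Gamma_j^{\pm1}$ costs only powers of $t$, so it preserves $\cK^{-\infty}$.

\begin{lemma}\label{lem:frozen}
There are $t_0,\eta>0$ such that the closure $\cW$ of $\{V_j(t):t\ge t_0,\ 1\le j\le J\}$ in $\cS$ has the following properties. It is compact. For $q\in\cW$, zero energy is regular for $H_0+q$ and there is no spectrum in $[-2\eta,0)$. The projection $\Pi(q)$ onto the negative spectrum is continuous as a map $\cW\to\cS_2$, and $\Pi_j(t):=\Pi(V_j(t))\in\cK^0$.
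\end{lemma}

\begin{proof}
Bounded subsets of $\cS$ are precompact. The operator $(H_0+\lambda)^{-1}q$ is compact on $C_0(\R^n)$ and norm continuous in $(\lambda,q)\in[0,\infty)\times\cS$. Regularity of zero energy means that $I+H_0^{-1}q$ is invertible. The limit points in (A3) form a compact set. So for some $\eta>0$, the operator $I+(H_0+\lambda)^{-1}q$ is invertible for $0\le\lambda\le2\eta$ and all $q$ in a neighborhood of this set. That neighborhood contains $\cW$ if $t_0$ is large.

Let $\cC$ be a circle with diameter $[-\Lambda,-\eta]$, where $\Lambda$ is large. Let $A$ range over a bounded set of self-adjoint elements of $\cS_2$ with small operator norm. Then
\begin{equation}\label{eq:R}
R=(H_0+q+A-\zeta)^{-1},\qquad q\in\cW,\ \zeta\in\cC,
\end{equation}
is an equicontinuous family on $\cS$. Indeed, $R$ is uniformly bounded on $L^2$, and one iterates $R=R_0-R_0(q+A)R$. Here $R_0=(H_0-\zeta)^{-1}$ gains two derivatives and preserves polynomial weights.

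The same iteration shows that the normalized eigenfunctions with negative eigenvalues form a bounded subset of $\cS$. The Riesz projection $\Pi(q)$ is norm continuous and of finite rank, so its rank is bounded on $\cW$. Hence it is bounded in $\cS_2$, and by precompactness it is continuous in $\cS_2$. Finally, differentiating the Riesz integral shows that the self-adjoint operators $t^l\partial_t^l\Pi_j$ are equicontinuous on $\cS$. In the Leibniz expansion of $\partial_t^l\Pi_j=\partial_t^l(\Pi_j^2)$, every term has a factor with fewer than $l$ derivatives. By induction, $t^l\partial_t^l\Pi_j$ is bounded in $\cS_2$.
\end{proof}

The projections $\Pi_j$ can be corrected so that their sum is exactly invariant.

\begin{prop}\label{prop:P}
There is an orthogonal projection $\Pb$ of finite rank such that
\[
P(t):=U(t,0)\Pb U(0,t)=\sum_j\Gamma_jP_j\Gamma_j^{-1},\qquad P_j\in\cK^0,\quad P_j-\Pi_j\in\cK^{-1}.
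\]
\end{prop}

\begin{proof}
Fix $j$ and put $h=H_0+V_j(t)$ and $\cD Q=\dot Q-\dot c_j\cdot[\nabla,Q]$. Then $\cD$ is a derivation which maps $\cK^m$ to $\cK^{m-1}$ and preserves self-adjointness. Let $Q_0=\Pi_j$ and $A_{-1}=0$. For $k\ge0$ and large $t$, let
\[
A_k=i[\cD Q_k,Q_k],
\]
and let $Q_{k+1}$ be the spectral projection of $h-A_k$ for the interior of $\cC$. We claim that $A_k-A_{k-1}$ and $Q_{k+1}-Q_k$ lie in $\cK^{-k-1}$. For $A_k-A_{k-1}$ this follows from $Q_k-Q_{k-1}\in\cK^{-k}$, or from $Q_0\in\cK^0$ if $k=0$. For $Q_{k+1}-Q_k$ it then follows from the resolvent identity and \eqref{eq:R}.

Since $Q_k$ is a projection, $[A_k,Q_k]=i\cD Q_k$. Also $[h,Q_{k+1}]=[A_k,Q_{k+1}]$. Therefore
\[
\cD Q_{k+1}+i[h,Q_{k+1}]=\cD(Q_{k+1}-Q_k)+i[A_k,Q_{k+1}-Q_k]\in\cK^{-k-2}.
\]
Asymptotic summation gives a self-adjoint $Q^j\in\cK^0$, defined for all $t\ge0$, with $Q^j-Q_k\in\cK^{-k-1}$ for all $k$. It satisfies $\cD Q^j+i[h,Q^j]\in\cK^{-\infty}$.

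Put $\bar P=\sum_j\Gamma_jQ^j\Gamma_j^{-1}$. Since the wells separate linearly, the product of $\Gamma_jQ^j\Gamma_j^{-1}$ with $\Gamma_kV_k\Gamma_k^{-1}$ or $\Gamma_kQ^k\Gamma_k^{-1}$ is in $\cK^{-\infty}$ for $k\ne j$. Together with \eqref{eq:frame} this gives
\[
E:=\partial_t\bar P+i[H(t),\bar P]\in\cK^{-\infty},\qquad \|\bar P^2-\bar P\|\to0.
\]
Hence $U(0,s)\bar P(s)U(s,0)$ converges in norm to an orthogonal projection $\Pb$, and
\[
P(t)-\bar P(t)=\int_t^\infty U(t,s)E(s)U(s,t)\,ds.
\]
Schwartz seminorms grow polynomially under $U$, so the right-hand side decays in $\cS_2$ faster than any power of $t$. So do its time derivatives, because $\partial_t(P-\bar P)=-i[H,P-\bar P]-E$. Thus $P-\bar P\in\cK^{-\infty}$, and we include this term in $P_1$. The projection $\Pb$ is compact, hence of finite rank.
\end{proof}

We use $P(t)$ to damp the bound states. Let $\chi\ge0$ be smooth, with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. Set
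\begin{equation}\label{eq:B}
B_j=\Gamma_j(V_j-i\chi P_j)\Gamma_j^{-1},\qquad \sum_jB_j=V-i\chi P.
\end{equation}
The propagator of $H_0+\sum_jB_j$ is
\begin{equation}\label{eq:Ut}
\wt U(t,s)=U(t,s)\big(I-P(s)+e^{-\int_s^t\chi}P(s)\big).
\end{equation}

\section{Local decay}\label{sec:decay}

We use two known estimates. The first is due to Jensen and Kato \cite{JK} for $n=3$ and to Jensen \cite{Jen1,Jen2} for $n\ge4$. There is $N=N(n)$, which we take $\ge n$, such that for real $q\in\cS$ with regular zero energy
\begin{equation}\label{eq:JK}
\big\|\la x\ra^{-N}e^{-i\tau(H_0+q)}(I-\Pi(q))\la x\ra^{-N}\big\|_{2\to2}\le C(q)\la\tau\ra^{-n/2}.
\end{equation}
The second is the smoothing estimate \cite{KY}
\begin{equation}\label{eq:KY}
\int_\R\|\la x\ra^{-1}e^{i\tau H_0}f\|_2^2\,d\tau\les\|\la\nabla\ra^{-1/2}f\|_2^2.
\end{equation}
Write $\rho_z(x)=\la x-z\ra^{-N}$. For $q\in\cW$ put $b_q=q-i\Pi(q)$ and $h_q=H_0+b_q$.

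\begin{lemma}\label{lem:decay}
Uniformly in $q\in\cW$, $z\in\R^n$ and $\tau,\tau'\ge0$,
\begin{equation}\label{eq:fr1}
\|\rho_0\,e^{-i\tau h_q}e^{-i\tau'H_0}\rho_z\|_{2\to2}\les\la\tau+\tau'\ra^{-n/2}.
\end{equation}
For each $M>0$ there is a function $\eps_M(z)$, tending to $0$ as $|z|\to\infty$, such that
\begin{equation}\label{eq:fr2}
\Big\|\rho_0\int_0^Me^{-i\tau h_q}\rho_zf(\tau)\,d\tau\Big\|_2\le\eps_M(z)\sup_\tau\|f(\tau)\|_2,\qquad q\in\cW.
\end{equation}
\end{lemma}

\begin{proof}
The propagator $e^{-i\tau h_q}$ equals $e^{-i\tau(H_0+q)}(I-\Pi(q)+e^{-\tau}\Pi(q))$. So \eqref{eq:JK} gives \eqref{eq:fr1} for $\tau'=0$, $z=0$ and each fixed $q$. The operator $\rho_0^{-1}b_q\rho_0^{-1}$ is bounded and norm continuous in $q$. Since $n\ge3$,
\[
\int_\R\la\tau-s\ra^{-n/2}\la s\ra^{-n/2}\,ds\les\la\tau\ra^{-n/2}.
\]
By Duhamel's formula the estimate therefore persists, with twice the constant, in a neighborhood of $q$. By compactness it is uniform on $\cW$. The general case of \eqref{eq:fr1} follows from the free bound $\|\rho_0e^{-i\tau H_0}\rho_z\|\les\la\tau\ra^{-n/2}$ and
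\[
e^{-i\tau h_q}e^{-i\tau'H_0}=e^{-i(\tau+\tau')H_0}-i\int_0^\tau e^{-i(\tau-s)h_q}b_q\,e^{-i(s+\tau')H_0}\,ds.
\]

For \eqref{eq:fr2} we need, by duality, that $\int_0^M\|\rho_ze^{i\tau h_q^*}\rho_0g\|_2\,d\tau\to0$ uniformly in $\|g\|_2\le1$. The operators $e^{i\tau h_q^*}$ are contractions and $\rho_0^{-1}b_q^*$ is bounded. So Duhamel's formula reduces this to the same statement with $H_0$ in place of $h_q^*$. By \eqref{eq:KY} and translation invariance, the frequencies $|\xi|>R$ of $\rho_0g$ contribute $O(M^{1/2}R^{-1/2})$. The functions $e^{i\tau H_0}1_{[|\nabla|\le R]}\rho_0g$, $0\le\tau\le M$, form a precompact subset of $L^2$. On such a set multiplication by $\rho_z$ tends to zero uniformly. Let $|z|\to\infty$ and then $R\to\infty$.
\end{proof}

At time $t$ we use the norms
\[
\|f\|_{j,\pm}=\|\la x-\gamma_j(t)\ra^{\pm N}f\|_2.
\]
By \eqref{eq:B}, $\|B_jf\|_{j,+}\les\|f\|_{j,-}$. The use of smoothing to decouple the wells in the next proof goes back to \cite{RSS}.

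\begin{prop}\label{prop:decay}
Let $I\subset\{1,\dots,J\}$ and $T>1$. Suppose $w\in C([1,T];L^2)$ solves
\[
Lw=\sum_{k\in I}(B_kw+F_k),\qquad w(1)=0,\qquad \|F_k(t)\|_{k,+}\le t^{-n/2}.
\]
Then $\|w(t)\|_{j,-}\le Ct^{-n/2}$ for $j\in I$ and $1\le t\le T$, with $C$ independent of~$T$.
\end{prop}

\begin{proof}
Let $m=\max_{j\in I}\sup_{1\le t\le T}t^{n/2}\|w(t)\|_{j,-}<\infty$. By Gronwall's inequality, $\|w(t)\|_2\le C(T_1)$ for $t\le T_1$. We will choose $M$ large, and then $T_1\ge2M+t_0$ large.

Fix $j\in I$ and $t\in[T_1,T]$, and freeze the $j$-th well at time $t$. That is, with $q=V_j(t)$ and $\Gamma^\sharp(s)=G_j(s)\Theta_{c_j(t)}$, put
\[
B^\sharp(s)=1_{[s\ge t/2]}\,\Gamma^\sharp(s)\,b_q\,\Gamma^\sharp(s)^{-1},\qquad 1\le s\le t.
\]
Since $c_j(s)-c_j(t)$ is bounded for $t/2\le s\le t$, we have $\|B^\sharp f\|_{j,+}\les\|f\|_{j,-}$ at time~$s$. The propagator of $H_0+B^\sharp$ is
\[
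U^\sharp(t,s)=\Gamma^\sharp(t)e^{-i\tau h_q}e^{-i\tau'H_0}\Gamma^\sharp(s)^{-1},\qquad \tau=\min(t-s,t/2),\quad\tau+\tau'=t-s.
\]
By \eqref{eq:fr1} it maps $\|\cdot\|_{k,+}$ at time $s$ to $\|\cdot\|_{j,-}$ at time $t$ with norm $\les\la t-s\ra^{-n/2}$, for every $k$. Now
\[
w(t)=-i\int_1^tU^\sharp(t,s)\Big[\sum_{k\in I}F_k+(B_j-B^\sharp)w+\sum_{k\in I\setminus\{j\}}B_kw\Big](s)\,ds.
\]
We estimate the contributions to $t^{n/2}\|w(t)\|_{j,-}$. The $F_k$ contribute $O(1)$. For the terms containing $w$, the interval $s\le M$ contributes at most $C(M)$. The interval $M\le s\le t-M$ contributes
\[
\les m\,t^{n/2}\int_M^{t-M}\la t-s\ra^{-n/2}s^{-n/2}\,ds\les M^{1-n/2}m.
\]
Let $t-M\le s\le t$. By (A1), (A2) and Proposition~\ref{prop:P},\[
\|(B_j-B^\sharp)w\|_{j,+}\le C(M)t^{-1}\|w\|_{j,-}.
\]
For $k\ne j$, the function $\Gamma^\sharp(s)^{-1}B_kw$ is localized within distance $CM$ of $z=\gamma_k(t)-\gamma_j(t)$. So \eqref{eq:fr2} bounds its contribution by $C(M)\eps_M(z)m$. Choosing first $M$ and then $T_1$, we obtain $m\le C+m/2$.
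\end{proof}

\section{A closer look at the fundamental solution}\label{sec:fund}

Fix $y\in\R^n$. All bounds in this section are uniform in $y$. Let
\[
u_0(t,x)=(4\pi it)^{-n/2}e^{i|x-y|^2/4t},\qquad u(t)=\wt U(t,0)\delta_y,\qquad f_k=u_0^{-1}B_ku.
\]
The following proposition is the heart of the paper.

\begin{prop}\label{prop:symbol}
For $T\in2^\Z$ and $1\le j\le J$ let
\[
\phi_{j,T}(t,x)=f_j(t,x+v_jt+c_j(T)),\qquad T/2\le t\le2T.
\]
For each $l\ge0$, the functions $(t\partial_t)^l\phi_{j,T}(t,\cdot)$ lie in a bounded subset of $\cS$ which does not depend on $t$, $T$, $y$.
\end{prop}

Let $\cA$ be the Banach algebra of functions $g(x)=\int e^{i\xi\cdot x}\nu(d\xi)$, normed by the total variation of $\nu$. Completing the square gives
\[
u_0(s)e^{i\xi\cdot x}=e^{i(\xi\cdot y-s|\xi|^2)}e^{-isH_0}\delta_{y-2s\xi}.
\]
Thus for $g\in\cA$, $e^{isH_0}(u_0(s)g)$ is a measure of total variation $\|g\|_\cA$. Moreover, for $0<s\le t$,
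\begin{equation}\label{eq:free}
e^{-i(t-s)H_0}(u_0(s)g)(x)=u_0(t,x)\,(e^{-i\theta H_0}g)\Big(y+\frac st(x-y)\Big),\qquad\theta=\frac{s(t-s)}t.
\end{equation}
Note that $\theta\simeq\min(s,t-s)$. If $g$ lies in a bounded subset of $\cS$, then
\begin{equation}\label{eq:schw}
|(e^{-i\theta H_0}g)(z)|\les\la\theta\ra^{-n/2}\big\la z/\la\theta\ra\big\ra^{-1}.
\end{equation}

For $c\in\R^n$ consider the commuting vector fields
\[
Y_0=t^2\partial_t+t(x-c)\cdot\nabla,\qquad Y_l=t\partial_l,\quad1\le l\le n.
\]
In the coordinates $\sigma=-1/t$, $z=(x-c)/t$ they are $\partial_\sigma$ and $\partial_{z_l}$, and
\begin{equation}\label{eq:pc}
u_0^{-1}\,t^2L\,u_0=i\partial_\sigma-i(y-c)\cdot\nabla_z+\Delta_z.
\end{equation}
Hence the operators $Z_\nu=u_0Y_\nu u_0^{-1}$ commute with each other and with $t^2L$. Explicitly,
\begin{equation}\label{eq:Z}
\begin{split}
Z_0&=t^2\partial_t+t(x-c)\cdot\nabla+\tfrac n2t-\tfrac i4\big(|x-c|^2-|y-c|^2\big),\\
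Z_l&=t\partial_l-\tfrac i2(x_l-y_l).
\end{split}
\end{equation}
A direct computation shows that \emph{each $Z_\nu$ commutes with each $G_k$}. Multi-indices for these fields are written $\alpha=(\alpha_0,\dots,\alpha_n)$.

We begin with short times. The use of $\cA$ here is as in \cite{JSS}, and related bounds are in \cite{Fuj}.

\begin{lemma}\label{lem:short}
For $0<t\le2$ one has $u=u_0a$, where $\|Y^\alpha a(t)\|_\cA\le C_\alpha\la c\ra^{\alpha_0}t^{|\alpha|}$.
\end{lemma}

\begin{proof}
Changing $c$ adds a combination of $Y_1,\dots,Y_n$ to $Y_0$, so we may take $c=0$. For $t\le2$ we have $\sum B_k=V$. Let $\mathcal V=t^2V$. The norm of $\cA$ is dilation invariant, whence $\|Y^\beta\mathcal V\|_\cA\le C_\beta|\sigma|^{-2-|\beta|}$. In view of \eqref{eq:pc} we set $a=\sum_{k\ge0}a_k$, where $a_0=1$ and
\[
a_{k+1}(\sigma)=-i\int_0^\infty e^{\tau(i\Delta_z+y\cdot\nabla_z)}(\mathcal Va_k)(\sigma-\tau)\,d\tau.
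\]
The exponential is an isometry of $\cA$, and $\partial_\sigma$, $\nabla_z$ pass under the integral. Thus $Y^\alpha a_k$ is a sum of $k^{|\alpha|}$ iterated integrals, in which the derivatives fall on the $k$ factors $\mathcal V$. Each of them has norm at most $C_\alpha^k\,t^{k+|\alpha|}/k!$. So the series converges and obeys the stated bounds. The function $u_0a$ solves $L(u_0a)=Vu_0a$, and $e^{itH_0}(u_0a)=\delta_y+O(t)$ in total variation. By uniqueness in $\cS'$ it equals $u$.
\end{proof}

By Lemma~\ref{lem:short} and \eqref{eq:free}, $e^{-i(t-1)H_0}u(1)$ is smooth for $t\ge1$, with derivatives of polynomial growth in $x$. Its difference from $u$ solves an inhomogeneous equation with Schwartz source, and so belongs to $C^\infty([1,\infty);\cS)$. This justifies the manipulations below.

Let $B_k^\beta=t^{-2}\ad_Z^\beta(t^2B_k)$, so that $B_k^0=B_k$. Applying $Z^\alpha$ to $t^2Lu=\sum_kt^2B_ku$ gives
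\begin{equation}\label{eq:comm}
LZ^\alpha u=\sum_kF_k^\alpha,\qquad F_k^\alpha:=\sum_{\beta\le\alpha}\binom\alpha\beta B_k^\beta Z^{\alpha-\beta}u=u_0\,t^{-2}Y^\alpha(t^2f_k).
\end{equation}

\begin{lemma}\label{lem:comm}
For $t\ge1$, all $\beta$ and all $N'$,
\[
\|\la x-\gamma_k(t)\ra^{N'}B_k^\beta f\|_2\le C_{\beta,N'}\,t^{|\beta|}\la c_k(t)-c\ra^{\beta_0}\|f\|_{k,-}.
\]
\end{lemma}

\begin{proof}
Put $e(t)=c_k(t)-c$. Since $G_k$ commutes with $Z_\nu$, \eqref{eq:Z} shows that up to terms independent of $x$, which drop out of all commutators,
\begin{align*}
\Gamma_k^{-1}Z_0\Gamma_k&=t^2\partial_t+t(x+e-t\dot c_k)\cdot\nabla-\tfrac i4|x|^2-\tfrac i2e\cdot x,\\
\Gamma_k^{-1}Z_l\Gamma_k&=t\partial_l-\tfrac i2x_l.
\end{align*}
Commutation with $\partial_l$, $x_l$, $x\cdot\nabla$ or $|x|^2$ preserves $\cP^m$. Also $t^2\partial_t$ maps $\cP^m$ to $\cP^{m+1}$, and $t^2\dot e=t^2\dot c_k\in S^1$. By induction, $\Gamma_k^{-1}B_k^\beta\Gamma_k$ is a polynomial in $e$ of degree at most $\beta_0$. Its coefficients lie in $\cP^{|\beta|}$ and do not depend on $c$ or $y$.
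\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symbol}]
Take $c=c_j(T)$. In the variables $(t,x')$ with $x'=x-v_jt-c$ one has $Y_0=t(t\partial_t+x'\cdot\nabla)$ and $Y_l=t\partial_l$. Also $|c_j(t)-c|\les1$ for $t\simeq T$. By Sobolev embedding it therefore suffices to show that
\begin{equation}\label{eq:goal}
\|\la x-\gamma_j(t)\ra^{N'}Y^\alpha(t^2f_j)\|_2\les T^{2+|\alpha|},\qquad T/2\le t\le2T,
\end{equation}
for all $\alpha$ and $N'$. For $T\le1$ this follows from Lemma~\ref{lem:short}, since then $f_j=V_j(t,x-\gamma_j(t))a$. Let $T\ge2$. For $1\le t\le2T$ we have
\begin{equation}\label{eq:tc}
t\la c_j(t)-c\ra\les t\big(1+\log(2T/t)\big)\les T.
\end{equation}
So by \eqref{eq:comm} and Lemma~\ref{lem:comm}, \eqref{eq:goal} is a consequence of
\begin{equation}\label{eq:fine}
\|Z^\alpha u(t)\|_{j,-}\les T^{|\alpha|}t^{-n/2},\qquad1\le t\le2T.
\end{equation}
Put $\ell=\log(2+T)$. Then $\la c\ra+\la c_k(t)-c\ra\les\ell$ for all $k$ and $t\le2T$.

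\smallskip\noindent\emph{Step 1.} We first show that for all $k$
\begin{equation}\label{eq:crude}
\|Z^\alpha u(t)\|_{k,-}\les\ell^{\alpha_0}t^{|\alpha|-n/2},\qquad1\le t\le2T.
\end{equation}
Assume this for all multi-indices of smaller length. Let $w_0(t)=e^{-i(t-1)H_0}(Z^\alpha u)(1)$. By Lemma~\ref{lem:short} and \eqref{eq:free}, $|w_0|\les\ell^{\alpha_0}t^{-n/2}$. The function $w=Z^\alpha u-w_0$ vanishes at time $1$ and solves
\[
Lw=\sum_k\Big(B_kw+B_kw_0+\sum_{0\ne\beta\le\alpha}\binom\alpha\beta B_k^\beta Z^{\alpha-\beta}u\Big).
\]
At times $s\in[1,t]$ the last two terms are $\les\ell^{\alpha_0}t^{|\alpha|}s^{-n/2}$ in $\|\cdot\|_{k,+}$, by Lemma~\ref{lem:comm}. Proposition~\ref{prop:decay} on the interval $[1,t]$ gives \eqref{eq:crude}.

If all $c_k$ are bounded, we may replace $\ell$ by $1$ and the proof is complete. In general we must remove the logarithm at the $j$-th well.

\smallskip\noindent\emph{Step 2.} Let $|\alpha|\ge1$, and let $w_1$ solve
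\[
Lw_1=\sum_{k\ne j}F_k^\alpha,\qquad w_1(1)=(Z^\alpha u)(1).
\]
We claim that
\begin{equation}\label{eq:w1}
\|w_1(t)\|_{j,-}\les\ell^{\alpha_0}t^{|\alpha|-1/8-n/2}\les T^{|\alpha|}t^{-n/2},\qquad1\le t\le2T.
\end{equation}
The data contribute $w_0$, which obeys this bound. Apply \eqref{eq:crude}, \eqref{eq:comm} and Lemma~\ref{lem:comm} with additional fields $Y_l=t\partial_l$. This shows that $(u_0^{-1}F_k^\alpha)(s,\cdot+\gamma_k(s))$ is $O(\ell^{\alpha_0}s^{|\alpha|})$ in $\cS$. By \eqref{eq:free} and \eqref{eq:schw},
\[
|(w_1-w_0)(t,x)|\les\ell^{\alpha_0}t^{-n/2}\sum_{k\ne j}\int_1^ts^{|\alpha|}\la\theta\ra^{-n/2}\Big\la\frac{x-(t-s)\xi-\gamma_k(s)}{\la\theta\ra}\Big\ra^{-1}ds,
\]
where $\xi=(x-y)/t$. The integral is $O(t^{|\alpha|})$ for all $x$. This suffices for bounded $t$. Because of the weight in $\|\cdot\|_{j,-}$, it also suffices in the region $|x-\gamma_j(t)|\ge t^{1/2}$.

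So let $t$ be large and $|x-\gamma_j(t)|\le t^{1/2}$. The interval $s\le t/2$ contributes $\les t^{|\alpha|-1}\int_1^ts^{1-n/2}ds\les t^{|\alpha|-1/2}$. The interval $t/2\le s\le t-t^{1/4}$ contributes $\les t^{|\alpha|-1/8}$. On the remaining interval, $\theta\le t^{1/4}$ and $\gamma_k(s)=\gamma_k(t)+O(t^{1/4})$. Put $d=x-\gamma_k(t)$, so that $|d|\simeq t$. If $|d-(t-s)\xi|\le t^{1/2}$ for some $s$ in this interval, then $|\xi|\gtrsim t^{3/4}$. The set of such $s$ therefore has measure $\les t^{-1/4}$. For the other $s$, the last factor of the integrand is $\les t^{-1/4}$. So this interval contributes $\les t^{|\alpha|-1/4}$, and \eqref{eq:w1} follows.

\smallskip\noindent\emph{Step 3.} We prove \eqref{eq:fine} by induction on $|\alpha|$. The case $\alpha=0$ is \eqref{eq:crude}. For $|\alpha|\ge1$, the function $w=Z^\alpha u-w_1$ vanishes at time $1$ and solves
\[
Lw=B_jw+B_jw_1+\sum_{0\ne\beta\le\alpha}\binom\alpha\beta B_j^\beta Z^{\alpha-\beta}u.
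\]
The last two terms are $\les T^{|\alpha|}t^{-n/2}$ in $\|\cdot\|_{j,+}$, by \eqref{eq:w1}, \eqref{eq:tc}, Lemma~\ref{lem:comm} and the induction hypothesis. Proposition~\ref{prop:decay} with $I=\{j\}$ and \eqref{eq:w1} give \eqref{eq:fine}.
\end{proof}

\section{The kernel of $W_+$ and the proofs of Theorems~\ref{thm:struct} and~\ref{thm:Lp}}

For $f\in\cS$ we have $\|V(t)e^{-itH_0}f\|_2\les t^{-n/2}\|f\|_1$. So $W_+$ exists by Cook's method, and it is an isometry. Likewise $\|P(t)e^{-itH_0}f\|_2\to0$, which gives $\Pb W_+=0$. Proposition~\ref{prop:symbol} implies $\|B_j(t)\wt U(t,0)f\|_2\les t^{-n/2}\|f\|_1$. Hence $e^{itH_0}\wt U(t,0)$ converges strongly. By \eqref{eq:Ut} its limit is that of $e^{itH_0}U(t,0)(I-\Pb)$, namely $W_+^*(I-\Pb)=W_+^*$. Thus $W_+^*$ is isometric on $\ker\Pb$, so $W_+W_+^*=I-\Pb$. Moreover
\begin{equation}\label{eq:W}
W_+^*f=f-i\sum_j\int_0^\infty e^{itH_0}B_j(t)\wt U(t,0)f\,dt,\qquad f\in\cS,
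\end{equation}
and the integral converges absolutely in $L^2$.

Let $\psi\in C_c^\infty((\frac12,2))$ satisfy $\sum_{T\in2^\Z}\psi(t/T)=1$ for $t>0$. Let $K_{j,T}(x,y)$ be the kernel of $\int\psi(t/T)e^{itH_0}B_j(t)\wt U(t,0)\,dt$.

\begin{lemma}\label{lem:kernel}
With $c=c_j(T)$, for every $m$,
\[
|K_{j,T}(x,y)|\le C_m\,k_{j,T}(x,y),\qquad k_{j,T}:=T^{1-n}\Big\la\frac{x-y}T\Big\ra^{-m}\Big\la\frac{|x-c|^2-|y-c|^2}T\Big\ra^{-m}.
\]
\end{lemma}

\begin{proof}
The kernel of $e^{itH_0}B_j(t)\wt U(t,0)$ is
\[
(4\pi t)^{-n}\int_{\R^n}e^{i(|x'-y|^2-|x'-x|^2)/4t}f_j(t,x')\,dx'.
\]
The phase equals $(|y-c|^2-|x-c|^2)/4t+(x'-c)\cdot(x-y)/2t$. Replacing $x'$ by $x'+v_jt+c$, we obtain
\[
K_{j,T}(x,y)=e^{iv_j\cdot(x-y)/2}\int_0^\infty e^{i(|y-c|^2-|x-c|^2)/4t}\,\frac{\psi(t/T)}{(4\pi t)^n}\,\widehat\phi_{j,T}\Big(t,\frac{y-x}{2t}\Big)\,dt,
\]
where $\widehat\phi(\xi)=\int e^{-ix\cdot\xi}\phi(x)\,dx$. By Proposition~\ref{prop:symbol}, any power of $t\partial_t$ applied to the last factor is $O(\la(x-y)/T\ra^{-m})$. Integrate by parts $m$ times in the variable $T/t$.
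\end{proof}

From now on $m=2n$.

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
The kernels $k_{j,T}$ are symmetric. By \eqref{eq:W} and Schur's test, the $L^p$ bounds for $W_+^*$ and $W_+$ will follow from
\[
\sup_y\sum_{T\in2^\Z}I_T<\infty,\qquad I_T:=\int k_{j,T}(x,y)\,dx.
\]
Let $R=|y-c|$ and $r=|x-c|$. Dropping the last factor of $k_{j,T}$ gives $I_T\les T$, which handles $T\le1$. Dropping the middle factor gives
\[
I_T\les T^{1-n}\int_0^\infty\la(r^2-R^2)/T\ra^{-m}r^{n-1}dr\les(R/T)^{n-2}+T^{1-n/2}.
\]
Finally, the integral of the middle factor over any sphere is $O(T^{n-1})$, whence
\[
I_T\les\int_0^\infty\la R(r-R)/T\ra^{-m}dr\les T/R.
\]
Now $R=|y|+O(\log(2+T))$. Since $n\ge3$, the second bound is summable over $T\ge\max(1,|y|)$, uniformly in $y$. For $1\le T\le|y|$ with $|y|$ large we have $R\ge|y|/2$, and the third bound is summable. If $|y|$ is not large, this range contains a bounded number of terms, each $O(1)$.

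It remains to prove \eqref{eq:disp}. By Proposition~\ref{prop:symbol}, $f_k(s,\cdot+\gamma_k(s))$ is bounded in $\cS$ for $s>0$. Duhamel's formula for $Lu=u_0\sum_kf_k$, together with \eqref{eq:free} and \eqref{eq:schw}, gives
\[
|u(t,x)|\les t^{-n/2}\Big(1+\int_0^t\la\theta\ra^{-n/2}ds\Big)\les t^{-n/2}.
\]
Since $U(t,0)(I-\Pb)=\wt U(t,0)(I-\Pb)$ and $\Pb$ is bounded on $L^1$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:struct}]
Put $D=|x-y|+||x|^2-|y|^2|$. For bounded $c$ we have $D\simeq|x-y|+||x-c|^2-|y-c|^2|$. Therefore
\[
\sum_Tk_{j,T}(x,y)\les\sum_TT^{1-n}(1+D/T)^{-m}\les D^{1-n}.
\]
As $D$ is symmetric, this proves \eqref{eq:K} for both $W_+^*$ and $W_+$.

Write $y=x-s\omega$ with $s\in\R$ and $\omega\in\Sph^{n-1}$, so that $dy=\frac12|s|^{n-1}ds\,d\omega$. Substitute $s=2(x\cdot\omega-r)$. Then $y=S_\omega x+2r\omega$ and $|x|^2-|y|^2=2rs$, whence $D=|s|(1+2|r|)$. Thus \eqref{eq:struct} holds with
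\[
g(x,r,\omega)=|s|^{n-1}K(x,S_\omega x+2r\omega),\qquad|g|\les(1+2|r|)^{1-n}.\qedhere
\]
\end{proof}

\section{Faster time dependence and the proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}

Let $\vartheta(t)=\la t\ra^\eps$, and let $\Phi$ be supported over a ball $B\subset\R^n$. The norm of $1_Be^{-itH_0}1_B$ is integrable in $t$. By \eqref{eq:KY} and Duhamel's formula, for small $\kappa$,
\[
\|1_B(U(t,0)-e^{-itH_0})g\|_{L^2_{t,x}}\les|\kappa|\,\|g\|_2.
\]
Hence
\begin{equation}\label{eq:born}
\la W_+f,g\ra=\la f,g\ra+i\kappa\,\mathcal B(f,g)+O(\kappa^2\|f\|_2\|g\|_2),
\end{equation}
where
\[
\mathcal B(f,g)=\int_0^\infty\big\la\Phi(\vartheta(t),\cdot)e^{-itH_0}f,\,e^{-itH_0}g\big\ra\,dt.
\]
Expand $\Phi=\sum_ke^{ik\vartheta}\Phi_k(x)$ and fix $k\ne0$ with $\Phi_k\not\equiv0$. For $a,b\in C_c^\infty(\R^n\setminus\{0\})$ and large $R$ define
\[
\widehat f_R(\xi)=a(\xi)e^{iR|\xi|},\qquad\widehat g_R(\xi)=b(\xi)e^{iR|\xi|+ik\vartheta(R/2|\xi|)}.
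\]
Their $L^2$ norms do not depend on $R$. The first two $\lambda$-derivatives of $\vartheta(R/2\lambda)$ have size $\simeq R^\eps$ on compact subsets of $(0,\infty)$. In particular $\la f_R,g_R\ra\to0$.

In polar coordinates,
\begin{gather*}
e^{-itH_0}f_R(x)=\int_0^\infty e^{i(R\lambda-t\lambda^2)}A_a(\lambda,x)\,d\lambda,\\
A_a(\lambda,x):=\frac{\lambda^{n-1}}{(2\pi)^n}\int_{\Sph^{n-1}}a(\lambda\omega)e^{i\lambda\omega\cdot x}d\omega.
\end{gather*}
The same holds for $g_R$ with amplitude $A_be^{ik\vartheta(R/2\lambda)}$. Unless $t\simeq R$, the integral for $f_R$ is $O((R+t)^{-2})$ on $B$. So these times contribute $o(1)$ to $\mathcal B(f_R,g_R)$. For $t\simeq R$ we use
\[
\int e^{i(R\lambda-t\lambda^2)}h(\lambda)\,d\lambda=\Big(\frac\pi{it}\Big)^{1/2}e^{iR^2/4t}h\Big(\frac R{2t}\Big)+O\big(t^{-3/2}\|h\|_{H^3}\big).
\]
The errors contribute $O(R^{3\eps-1})=o(1)$. Substituting $\lambda=R/2t$, we find
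\begin{align*}
\mathcal B(f_R,g_R)&=\pi\int_0^\infty\!\!\int\Phi(\vartheta(R/2\lambda),x)\,e^{-ik\vartheta(R/2\lambda)}A_a\overline{A_b}\,dx\,\frac{d\lambda}\lambda+o(1)\\
&\longrightarrow\mathcal B_\infty:=\pi\int_0^\infty\!\!\int\Phi_k\,A_a\overline{A_b}\,dx\,\frac{d\lambda}\lambda.
\end{align*}
The limit is a constant multiple of the integral of $\lambda^{2n-3}a(\lambda\omega)\overline{b(\lambda\omega')}\,\widehat\Phi_k(\lambda\omega'-\lambda\omega)$ over $\lambda,\omega,\omega'$. Since $\widehat\Phi_k\not\equiv0$, we can fix $a,b$ with $\mathcal B_\infty\ne0$. By \eqref{eq:born}, for small $\kappa\ne0$,
\begin{equation}\label{eq:low}
\liminf_{R\to\infty}|\la W_+f_R,g_R\ra|>0.
\end{equation}

For $|x|\le R/2$, integration by parts in $\lambda$ shows that $f_R$ and $g_R$ are $O(R^{-\infty})$. For $|x|\ge R/2$, stationary phase on the sphere gives
\[
A_a(\lambda,x)=|x|^{-(n-1)/2}\sum_\pm e^{\pm i\lambda|x|}a_\pm(\lambda,x),
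\]
where $a_\pm$ and their $\lambda$-derivatives are bounded, and likewise for $A_b$. It follows that $|f_R(x)|\les R^{-(n-1)/2}\la|x|-R\ra^{-2n}$, whence $\|f_R\|_1\les R^{(n-1)/2}$. Van der Corput's lemma gives $\|g_R\|_\infty\les R^{-(n-1+\eps)/2}$. Interpolating with $L^2$, we obtain for $1\le p<2$
\[
\|f_R\|_p\|g_R\|_{p'}\les R^{-\eps(1/p-1/2)}\longrightarrow0.
\]
In view of \eqref{eq:low}, $W_+$ is unbounded on $L^p$. For $2<p\le\infty$, remove the factor $e^{ik\vartheta(R/2|\xi|)}$ from $\widehat g_R$ and multiply $\widehat f_R$ by its conjugate. This leaves $\mathcal B_\infty$ unchanged and exchanges the norm estimates for $f_R$ and $g_R$. Theorem~\ref{thm:sharp} follows.

\end{document}
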